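\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Assum}[Th]{Assumption}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}
\def\E{\mathcal{E}}
\def\R{\mathcal{R}}
\def\W{\mathcal{W}}
\def\diam{\operatorname{diam}}
\def\e{\varepsilon}

\begin{document}
\begin{center}
{\bf\Large Resistances between balls determine conductive homogeneity and heat kernel estimates}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
On a volume doubling graph with an upper bound for the conductances of annuli, we prove that the $p$-Poincar\'e inequality is equivalent to an upper bound for the $p$-resistances between pairs of small balls. There is no restriction on $p\ge1$ or on the dimension, and no symmetry is assumed. It follows that $p$-conductive homogeneity is decided by conductances alone, also below the Ahlfors regular conformal dimension. It also follows that sub-Gaussian heat kernel estimates are characterised by volumes and effective resistances, also for transient graphs. We apply the method to locally symmetric self-similar sets in $\mathbb R^N$. In particular, every simplex-based one without isolated contacts is $p$-conductively homogeneous for all $p\ge1$, even if its isometry group is trivial.
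\end{abstract}

\tableofcontents

\section{Introduction}

This paper has two aims. The first is to show that conductive homogeneity can be read off from conductances, for every exponent and in every dimension. The second is to find conductively homogeneous self-similar sets in $\mathbb R^N$ that have no global symmetry.

Conductive homogeneity is the condition under which Kigami \cite{Ki} obtains Sobolev spaces on a compact metric space as scaling limits of discrete $p$-energies. His theory grew out of the constructions of Brownian motion on the Sierpinski carpet \cite{BB1,KZ}. It is meant for spaces where upper gradients \cite{HKST} are not the right tool. The condition compares a conductance with a neighbour disparity constant, which is the best constant in a Poincar\'e-type inequality. Conductances can be estimated by exhibiting families of paths. The disparity constant concerns averages of arbitrary functions and is much harder to reach.

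So far the passage from conductances to averages has been available in low dimensions. Suppose that a ball of radius $r$ has volume about $r^\alpha$ and that an annulus of radius $r$ has $p$-conductance about $r^{\alpha-\beta}$.
\begin{itemize}
\item If $\alpha<\beta$, points have positive capacity. This is the range $p>\dim_{AR}$, in which homogeneity is equivalent to the ``knight move'' condition on conductances \cite[Theorem 3.33]{Ki}. The results of Kigami and Ota \cite{KO} on polygon-based sets rest on that equivalence. For $p=2$ it is also the range in which Barlow, Coulhon and Kumagai \cite{BCK} characterise heat kernel estimates by resistances between points.
\item If $\alpha-\beta<1$, curves have positive capacity. Here Murugan and Shimizu \cite{MS} derive the Poincar\'e inequality from conductances between balls. Their argument continues the theory of Loewner spaces \cite{HK,BoK,BK}, where $\alpha=\beta$.
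\end{itemize}
Neither mechanism works when $\alpha-\beta\ge1$, as for the usual energy on $\mathbb Z^3$. Results in that range have relied on symmetry. See \cite{BB2,GSC} for generalised Sierpinski carpets, and \cite{AE} for conductance estimates on other symmetric spaces.

We remove the restriction. For simplicity, consider a connected infinite graph of bounded degree with $\#B(x,r)\asymp r^\alpha$, and let $\beta>0$. Write $\E(u;U)$ for the sum of $|u(x)-u(y)|^p$ over the edges in $U$. Write $\R(P,P';U)$ for the reciprocal of the least energy in $U$ of a function equal to $1$ on $P$ and $0$ on $P'$.

\begin{Th}[a case of Theorem~\ref{main}]\label{I1}
Let $p\ge1$. Assume that the $p$-conductance between $B(x,r)$ and $B(x,2r)^c$ is at most $Cr^{\alpha-\beta}$. Then the Poincar\'e inequality
\[
\sum_{B(z,R)}|u-u_{B(z,R)}|^p\le CR^\beta\,\E(u;B(z,AR))
\]
holds for some $A$ and $C$ if and only if, for some $A$,
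\[
\R\big(B(x,r),B(y,r);B(z,AR)\big)=o(R^\beta r^{-\alpha})\quad\text{as }r/R\to0,
\]
uniformly over $r\ge1$ and $x,y\in B(z,R)$ with $d(x,y)\ge3r$.
\end{Th}

Inserting a potential into the Poincar\'e inequality gives the bound $O(R^\beta r^{-\alpha})$. So any uniform gain over this obvious bound, tested only on balls, implies the whole inequality.

Now let $p=2$. Combining the theorem with \cite{BB3} and with Eriksson-Bique's solution \cite{EB} of the resistance conjecture, we obtain a criterion for heat kernel estimates. It contains no Poincar\'e, Harnack or cutoff Sobolev inequality. In the transient case it is the following counterpart of \cite{BCK}.

\begin{Th}[= Theorem~\ref{trans}]
Let $\alpha>\beta\ge2$. The random walk has two-sided sub-Gaussian heat kernel estimates with walk dimension $\beta$ if and only if, for some $A\ge2$,
\[
\R\big(B(x,r),B(y,r);B(x,A\,d(x,y))\big)\asymp r^{\beta-\alpha}\quad\text{whenever }d(x,y)\ge3r\ge3.
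\]
\end{Th}

For compact metric spaces, the same theorem gives a characterisation of $p$-conductive homogeneity by conductances for all $p\ge1$; see Theorem~\ref{CH}.

Our examples are higher-dimensional relatives of the sets in \cite{KO}. The polygon is replaced with an alcove of a Euclidean reflection group, such as a cube or a Coxeter simplex.

\begin{Th}[= Theorems~\ref{KM} and \ref{narrow}]
Let $K\subset\mathbb R^N$ be a locally symmetric alcove-based self-similar set in the sense of Definition~\ref{alc}, and let $p\ge1$. Then $K$ is $p$-conductively homogeneous if and only if it satisfies the knight move condition. If the alcove is a simplex, this is always the case.
\end{Th}

The idea behind all the proofs is an induction on scales. Suppose that the Poincar\'e inequality holds below scale $R$ with a constant $D$, however large. Then a function can be made constant on a small ball at a cost of $CD$ times its energy near that ball. A typical small ball carries only its share of the total energy. Applying the resistance bound to the modified function, we get the Poincar\'e inequality at scale $R$ with constant $D/2+C'$. So the constants stay bounded.

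The modification is a discrete version of the Whitney blending of \cite{EB}, which is in turn modelled on Jones' extension operator \cite{Jo}. In \cite{EB} the Poincar\'e inequality is a hypothesis. What is new here is to use the linear dependence on its constant to prove it. The folding and unfolding of paths in our examples follow \cite{BK,Ki,KO}.

Two limitations should be stated. Our resistance condition includes a rate in $r/R$, whereas the knight move condition does not, and we dispense with the rate only for alcove-based sets. Also, our heat kernel estimates concern random walks on graphs, and we do not discuss their scaling limits.

The paper is organised as follows. Section~\ref{NET} introduces networks and states the main theorem. Sections~\ref{HEAT} and \ref{HOM} present its consequences for heat kernels and for conductive homogeneity. Alcove-based sets are defined in Section~\ref{ALC}, and our results on them are stated in Section~\ref{RES}. Section~\ref{PIN} contains the lemma on which everything rests. The theorems are proved in Sections~\ref{PF1}, \ref{PF2} and \ref{PF3}.

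\section{Networks and resistances between balls}\label{NET}

In this section we fix the framework and state the main theorem. Throughout the paper, $1\le p<\infty$.

\begin{Def}
A \emph{network} is a connected, finite or countable graph $(V,E)$ with conductances $c_{xy}=c_{yx}>0$ on its edges, a measure $\nu$ on $V$, and a metric $d$ on $V$. The metric need not be the graph metric. Balls are open, $\lambda B(x,r)=B(x,\lambda r)$, and $u_B$ is the $\nu$-average of $u$ on $B$. For $U\subset V$ and disjoint $P,P'\subset U$, define
\begin{gather*}
\E(u;U)=\sum_{\{x,y\}\in E,\ x,y\in U}c_{xy}|u(x)-u(y)|^p,\\
\R(P,P';U)^{-1}=\inf\{\E(u;U): u|_P=1,\ u|_{P'}=0\}.
\end{gather*}
\end{Def}

\begin{Assum}\label{ass}
There are $C_0\ge2$, $\theta>0$ and $\Psi:(0,\infty)\to(0,\infty)$, with $\Psi=1$ on $(0,1]$, such that the following hold.\\
(G1) $d(x,y)\ge1$ for $x\ne y$. If $\{x,y\}\in E$, then $d(x,y)\le C_0$ and $C_0^{-1}\nu(x)\le c_{xy}\le C_0\nu(x)$.\\
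(G2) $0<\nu(2B)\le C_0\nu(B)<\infty$ for every ball $B$.\\
(G3) Distinct $x,y$ are joined by a path in $B(x,C_0d(x,y))$.\\
(G4) $C_0^{-1}(R/r)^\theta\le\Psi(R)/\Psi(r)\le C_0(R/r)^{C_0}$ for $1\le r\le R$.\\
(Cap) For every ball $B$ of radius $r$ there is $\varphi:V\to[0,1]$ with $\varphi=1$ on $B$, $\varphi=0$ off $2B$, and $\E(\varphi;V)\le C_0\nu(B)/\Psi(r)$.
\end{Assum}

We call a constant \emph{structural} if it depends only on $p$, $C_0$ and $\theta$. The degrees are bounded by a structural constant. There are also structural $c,C,\gamma,\gamma'>0$ with
\begin{equation}\label{vd}
c\Big(\frac Rr\Big)^{\gamma'}\le\frac{\nu(B(x,R))}{\nu(B(x,r))}\le C\Big(\frac Rr\Big)^{\gamma}\qquad(1\le r\le R\le2\diam V).
\end{equation}
The upper bound comes from (G2). For the lower bound, let $C_0\le r\le\diam V/8$. Connectedness gives $y$ with $2r\le d(x,y)<3r$. So $\nu(B(x,4r))\ge(1+c)\nu(B(x,r))$ by (G2), and we iterate.

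\begin{Def}\label{PIR}
(1) We write ${\rm PI}(A,D,\varrho)$ if, for every ball $B$ of radius $r\le\varrho$ and every function $u$,
\[
\sum_{x\in B}|u(x)-u_B|^p\nu(x)\le D\,\Psi(r)\,\E(u;AB).
\]
The network satisfies (PI) if this holds with $\varrho=\infty$ for some $A\ge2$ and $D\ge1$.\\
(2) The network satisfies (R) if there is $A_0\ge2$ with the following property. For every $\e>0$ there is $\eta\in(0,1)$ such that
\begin{equation}\label{R}
\R(P,P';A_0B)\le\e\,\Psi(R)\Big(\frac1{\nu(P)}+\frac1{\nu(P')}\Big)
\end{equation}
whenever $B$ is a ball of radius $R\le2\diam V$, and $P,P'$ are balls centred in $B$, with radii in $[C_0,\eta R]$ and $3P\cap3P'=\emptyset$.
\end{Def}

The next theorem is the main result of this paper.

\begin{Th}\label{main}
Under Assumption~\ref{ass}, the conditions {\rm (PI)} and {\rm (R)} are equivalent. For a family of networks with the same $C_0$ and $\theta$, one of them holds with uniform constants if and only if the other does.
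\end{Th}

\begin{Rem}
To obtain (PI), the proof uses \eqref{R} for a single $\e$, determined by the structural constants and $A_0$. In the other direction, it gives \eqref{R} for all disjoint balls with radii in $[1,\eta R]$. Shrinking a ball increases the resistance, so Theorem~\ref{I1} is a special case.
\end{Rem}

\section{Heat kernel estimates and resistances}\label{HEAT}

In this section $p=2$, the graph is infinite, and $d$ is the graph metric. We assume that $\nu(x)=\sum_yc_{xy}$, and that $c_{xy}\ge p_0\nu(x)$ on edges for some $p_0>0$. Let $\beta\ge2$ and $\Psi(r)=\max\{1,r\}^\beta$. Then (G1), (G3) and (G4) hold.

Let $h_n(x,y)$ be the density with respect to $\nu$ of the $n$-th step of the random walk that jumps from $x$ to $y$ with probability $c_{xy}/\nu(x)$. We say that ${\rm HK}(\beta)$ holds if, for $n\ge\max\{1,d(x,y)\}$,
\[
h_n(x,y)+h_{n+1}(x,y)\asymp\frac1{\nu(B(x,n^{1/\beta}))}\exp\Big(-c\Big(\frac{d(x,y)^\beta}n\Big)^{1/(\beta-1)}\Big),
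\]
where $c$ may differ in the upper and lower bounds. We use the following known result.

\begin{Th}[\cite{GT,BB3,EB}]\label{known}
${\rm HK}(\beta)$ is equivalent to the conjunction of {\rm (G2)}, {\rm (Cap)} and {\rm (PI)}.
\end{Th}

Necessity is contained in \cite{GT,BB3}. Sufficiency is proved in \cite{BB3} with a cutoff Sobolev inequality in place of (Cap), and \cite{EB}, applied to the cable system, allows the replacement. Theorem~\ref{main} now gives the next statement at once.

\begin{Th}\label{HKR}
${\rm HK}(\beta)$ is equivalent to the conjunction of {\rm (G2)}, {\rm (Cap)} and {\rm (R)}.
\end{Th}

For transient graphs of polynomial growth, the two resistance conditions merge into one.

\begin{Th}\label{trans}
Suppose that $\nu(B(x,r))\asymp r^\alpha$ for $r\ge1$, where $\alpha>\beta$. Then ${\rm HK}(\beta)$ holds if and only if there is $A\ge2$ such that
\begin{equation}\label{two}
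\R\big(B(x,r),B(y,r);B(x,A\,d(x,y))\big)\asymp r^{\beta-\alpha}\quad\text{for }d(x,y)\ge3r\ge3.
\end{equation}
\end{Th}

The proof is given in Section~\ref{PF2}.

\section{Conductive homogeneity and conductances}\label{HOM}

In this section, $\{K_w\}_{w\in T}$ is a partition of a compact connected metric space $(K,d)$, parametrised by a rooted tree as in \cite{Ki}. The $n$-th generation of $T$ is $T_n$, and $|w|=n$ for $w\in T_n$. For $U\subset T_n$, the set of its descendants in $T_{n+m}$ is $S^m(U)$. The set $E_n^*$ consists of the pairs of distinct elements of $T_n$ whose cells intersect. The set $\Gamma_M(w)$ consists of the vertices within $M$ steps of $w$ in $(T_n,E_n^*)$.

We also fix subsets $E_n\subset E_n^*$, whose elements we call \emph{admissible pairs}. They play the role of a covering system in \cite{Ki}. One may take $E_n=E_n^*$. In higher dimensions it is natural to take the pairs that share a facet.

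\begin{Assum}\label{part}
There are $L>1$, $\alpha>0$, an $\alpha$-Ahlfors regular measure $\mu$ on $K$, and points $x_w$ in a metric space containing $K$, with the following properties.\\
(P1) $\diam(K_w\cup\{x_w\})\le CL^{-|w|}$ and $\mu(K_w)=\sum_{v\in S^1(w)}\mu(K_v)\asymp L^{-\alpha|w|}$. Moreover $d(x_v,x_w)\ge cL^{-n}$ for distinct $v,w\in T_n$.\\
(P2) For every $t>0$ there is $\ell$ such that the following holds. If $U$ is a single vertex or an admissible pair, and $a,b\in S^k(U)$ satisfy $d(x_a,x_b)\le tL^{-|a|}$, then $a$ and $b$ are joined in $S^k(U)$ by a chain of at most $\ell$ admissible pairs.
\end{Assum}

These are conditions of the kind checked in \cite[Section 3]{KO}. Energies on $T_n$ use the edges $E_n^*$ with unit conductances, and averages use the weights $\mu(K_a)$. We fix any sufficiently large $M$. By (P2), we then have $d(x_a,x_b)\ge L^{-n}$ whenever $a$ descends from $w\in T_n$ and $b$ descends from $T_n\setminus\Gamma_M(w)$.

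\begin{Def}\label{defCH}
For disjoint $U_1,U_2\subset T_n$, let $\E_{p,m}(U_1,U_2)=\R(S^m(U_1),S^m(U_2);T_{n+m})^{-1}$. Define
\begin{gather*}
\E_m=\sup_{w\in T}\E_{p,m}\big(w,T_{|w|}\setminus\Gamma_M(w)\big),\\
\sigma_m=\sup_{\{w,v\}\text{ admissible}}\ \sup_u\frac{|u_{S^m(w)}-u_{S^m(v)}|^p}{\E(u;S^m(\{w,v\}))}.
\end{gather*}
We say that $K$ is \emph{$p$-conductively homogeneous} if $\sup_m\E_m\sigma_m<\infty$.
\end{Def}

Let $U$ be a single vertex or an admissible pair. We regard $S^m(U)$ as a network $H_{U,m}$. Its measure is $\nu(a)=L^{\alpha|a|}\mu(K_a)\asymp1$, and its metric is $c^{-1}L^{|a|}d(x_a,x_b)$, with $c$ as in (P1). Set
\[
\Psi(r)=L^{\alpha j}\E_0/\E_j\quad\text{for }L^j\le r<L^{j+1},\ j\ge0.
\]
We show in Section~\ref{PF2} that these networks satisfy Assumption~\ref{ass} uniformly.

\begin{Th}\label{CH}
For every $p\ge1$, the following are equivalent.\\
{\rm (1)} $K$ is $p$-conductively homogeneous.\\
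{\rm (2)} The networks $H_{U,m}$ satisfy {\rm (PI)} uniformly.\\
{\rm (3)} The networks $H_{U,m}$ satisfy {\rm (R)} uniformly.
\end{Th}

Condition (3) involves nothing but conductances.

\section{Locally symmetric alcove-based self-similar sets}\label{ALC}

In this section we define our examples and check that they fit the previous section. We use standard facts on affine Weyl groups \cite[Chapters V and VI]{Bou}.

Let $W$ be a discrete cocompact group generated by reflections of $\mathbb R^N$. Its mirrors cut the space into alcoves, which $W$ permutes simply transitively. An alcove $Q$ is a product $Q^1\times\dots\times Q^t$ of simplices. Each of its facets $F_i$, $i\in I$, comes from a facet of one factor. The unit cube is an example with $t=N$.

Place the origin at a special vertex of $Q$ and fix an integer $L\ge2$. Multiplication by $L$ maps mirrors to mirrors. A \emph{level-$n$ alcove} is a set $a=f_a(Q)$, where $f_a=L^{-n}g$ and $g\in W$. Each such alcove is tiled by alcoves of level $n+1$, and the maps $f_a$ are closed under composition.

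Two alcoves $a,b$ of the same level are \emph{adjacent} if they share a facet. In that case $f_b$ is $f_a$ followed by the reflection in this facet. So the facet equals $f_a(F_i)=f_b(F_i)$ for some $i$, which we call its \emph{type}. A set of alcoves is \emph{connected} if it is connected under adjacency. Paths of alcoves are understood in the same sense.

\begin{Def}\label{alc}
Let $S$ be a set of level-$1$ alcoves in $Q$. Identify $w\in T_n=S^n$ with the alcove $f_{w_1}\circ\dots\circ f_{w_n}(Q)$. Assume the following.\\
(S1) Every $F_i$ contains a facet of an element of $S$.\\
(S2) $S$ is connected.\\
(S3) (No isolated contacts.) Let $x$ belong to some element of $T_n$. Then the elements of $T_n$ containing $x$ form a connected set. For each $F_i$ containing $x$, one of them has a facet in $F_i$.\\
The compact set $K=\bigcup_{s\in S}f_s(K)$ is called a \emph{locally symmetric alcove-based self-similar set}. We put $K_w=f_w(K)$ and $N_*=\#S$. The admissible pairs are the adjacent ones.
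\end{Def}

For $\zeta\in T_k$ and $b\in T_j$, we call $S^j(\zeta)$ a \emph{$j$-block}, and we define the \emph{folding} $\psi_j(\zeta b)=b$. A subset of $T_j$ is \emph{spanning} if it is connected and, for every $i\in I$, it contains an alcove with a facet in $F_i$.

\begin{Lem}\label{geo}
{\rm (1)} Let $\zeta\ne\zeta'$. Then $\zeta b$ and $\zeta'b'$ are adjacent if and only if $\zeta$ and $\zeta'$ are adjacent across a facet of some type $i$, $b=b'$, and $b$ has a facet in $F_i$. In particular, $\psi_j$ maps connected sets to connected sets. If $Z\subset T_k$ is connected and $\Gamma\subset T_j$ is spanning, then $Z\Gamma=\{\zeta b:\zeta\in Z,b\in\Gamma\}$ is connected.\\
{\rm (2)} Suppose that a set of alcoves is connected without using facets of type $i$, and that $F_i$ comes from the factor $Q^l$. Then the projections of these alcoves to the $l$-th factor have a common point.\\
{\rm (3)} $K$ is connected and meets every $F_i$. Assumption~\ref{part} holds with $\alpha=\log N_*/\log L$.
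\end{Lem}

\begin{proof}
(1) If $\zeta b$ and $\zeta'b'$ share a facet, then so do $\zeta$ and $\zeta'$. The reflection in it exchanges both pairs, so $b=b'$. The converse and the consequences are immediate.

(2) On the $l$-th factor, the reflections in the facets other than $F_i$ fix the vertex of $Q^l$ opposite to $F_i$.

(3) By (S1), (S2), (1) and induction, every $T_n$ is spanning. Hence $K$ is connected, $K$ meets every $F_i$, and adjacent cells intersect. Let $x_w$ be the barycentre of $w$, and let $\mu$ be the self-similar measure with equal weights. Then (P1) follows from the open set condition.

For (P2), suppose first that the alcoves $a,b\in S^k(U)$ have a common point $x$. If they descend from the same element of $U$, then (S3) joins them through alcoves containing $x$, and the number of these is bounded. Otherwise $x$ lies on the facet shared by the two elements of $U$. By (S3) and (1), this facet can be crossed through alcoves containing $x$.

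In general, disjoint level-$n$ alcoves are at distance at least $cL^{-n}$. So we pass to ancestors that intersect, going up a number of generations bounded in terms of $t$. The descendants of the resulting chain form a connected set of bounded size.
\end{proof}

By (P2), the energy on $T_n$ changes by at most a constant factor if only the edges between adjacent alcoves are kept. We use this freely. We also take $M$ so large that the alcoves outside $\Gamma_M(w)$ are disjoint from $w$.

\section{Conductive homogeneity of alcove-based sets}\label{RES}

In this section $K$ is as in Definition~\ref{alc}. We state two theorems and give an example. The theorems are proved in Section~\ref{PF3}.

For a weight $\rho\ge0$ on vertices, write $\rho(\Gamma)=\sum_{a\in\Gamma}\rho(a)$, and let $\|\rho\|_p$ be its $\ell^p$-norm.

\begin{Def}\label{defW}
Define
\[
\W_m=\inf\{\|\rho\|_p^p:\rho(\Gamma)\ge1\text{ for every spanning }\Gamma\subset T_m\}.
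\]
Let $\kappa=\lim_m\E_m^{1/m}$, which exists and is positive by Lemma~\ref{Em} below. Define $\E_m^{(i)}$ in the same way as $\E_m$, keeping only the edges between alcoves adjacent across a facet of type different from $i$.
\end{Def}

\begin{Th}\label{KM}
For every $p\ge1$, the following are equivalent.\\
{\rm (a)} $K$ is $p$-conductively homogeneous.\\
{\rm (b)} (Knight move.) For every $k$ there is $c(k)>0$ such that $\E_{p,m}(w,v)\ge c(k)\E_m$ for all $m$ and all distinct $w,v\in T_k$.\\
{\rm (c)} $\inf_m\W_m/\E_m>0$.\\
If they hold, then $\E_m\asymp\kappa^m$.
\end{Th}

The second theorem says that homogeneity can fail only if the paths that avoid one type of facet already achieve the full growth of conductance.

\begin{Th}\label{narrow}
If $\liminf_{k\to\infty}\kappa^{-k}\max_i\E_k^{(i)}=0$, then $K$ is $p$-conductively homogeneous. In particular, if $Q$ is a simplex, then $K$ is $p$-conductively homogeneous for every $p\ge1$.
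\end{Th}

The last statement extends the phenomenon found for triangles in \cite[Theorem 6.1]{KO} to all dimensions and exponents, under the assumption (S3). The first condition is not necessary, as the full cube shows.

\begin{Ex}
Let $Q$ be a simplex, $N\ge2$, and $L$ large. Let $S$ consist of all the level-$1$ alcoves in $Q$ except one. Choose the omitted alcove so that it is disjoint from $\partial Q$ and is preserved by no nontrivial symmetry of $Q$. An isometry of $K$ preserves $Q$ and the largest hole. So the isometry group of $K$ is trivial.

The alcoves around a point remain connected when one of them is removed, because the Cayley graph of a finite Coxeter group does. By induction, every level-$n$ alcove in $Q$ that meets $\partial Q$ belongs to $T_n$. These two facts give (S1), (S2) and, again by induction, (S3). So $K$ is $p$-conductively homogeneous for every $p\ge1$, and $\Psi(r)\asymp r^\beta$ with $L^{\alpha-\beta}=\kappa$. Parallel lines in a facet of $Q$ give $\E_m\ge cL^{m(N-1-p)}$. Thus $\alpha-\beta\ge N-1-p$.

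Let $p=2$ and consider the adjacency graph on the increasing union $\bigcup_nL^nT_n$. Moving along the boundaries of larger and larger blocks shows that a $j$-block has graph diameter $O(L^j)$. So the graph metric is comparable to the Euclidean one. By Theorems~\ref{CH} and \ref{known}, the simple random walk satisfies ${\rm HK}(\beta)$. For $N\ge4$ we have $\alpha-\beta\ge1$, which is outside the range of \cite{Ki,KO,BCK,MS}.
\end{Ex}

\section{The pinning lemma}\label{PIN}

In this section we work under Assumption~\ref{ass} and estimate the cost of making a function constant on a ball. Constants $c,C$ depend only on the structural constants and $A$. They never depend on $D$.

If ${\rm PI}(A,D,\varrho)$ holds, $B$ has radius $r\le\varrho$, and $B_1,B_2\subset B$, then H\"older's inequality gives
\begin{equation}\label{avg}
|u_{B_1}-u_{B_2}|^p\le\frac{2^pD\,\Psi(r)}{\min\{\nu(B_1),\nu(B_2)\}}\,\E(u;AB).
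\end{equation}

\begin{Lem}\label{pin}
Let $A\ge2$, $D\ge1$ and $P=B(x,r)$ with $r\ge C_0$. Assume ${\rm PI}(A,D,6r)$. Then for every function $u$ there is $v$ such that $v=u_P$ on $P$, $v=u$ off $2P$, and
\[
\E(v;3P)\le CD\,\E(u;6AP).
\]
\end{Lem}

\begin{proof}
Put $\Lambda=14C_0A$ and
\[
\tau(y)=\max\{1/2,\ (2r-d(x,y))/\Lambda\}.
\]
This function is $\Lambda^{-1}$-Lipschitz. Choose a maximal disjoint family of balls $B(y_i,\tau_i/3)$, where $\tau_i=\tau(y_i)$. By maximality, the balls $B_i=B(y_i,\tau_i)$ cover $V$.

Put $B_i^*=7C_0B_i$. On $AB_i^*$ we have $\tau_i/2\le\tau\le3\tau_i/2$. By doubling, the balls $AB_i^*$ therefore have bounded overlap.

Write $j\sim i$ if $2B_j$ comes within distance $C_0$ of $B_i$. Then $d(y_i,y_j)\le\tau_i+2\tau_j+C_0$. Since $\tau$ is Lipschitz and $\tau_i\ge1/2$, this gives $d(y_i,y_j)\le5C_0\tau_i$. Hence $\tau_j\asymp\tau_i$, $B_j\subset B_i^*$, and the number of such $j$ is bounded. If $B_i$ meets $2P$, then $B_i^*$ has radius at most $4r$, and
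\[
B_i^*\subset6P,\qquad AB_i^*\subset6AP.
\]

Let $\varphi_i$ be the function given by (Cap) for $B_i$, and let $\chi_i=\varphi_i/\sum_j\varphi_j$. Define
\[
v=\sum_ia_i\chi_i,\qquad a_i=\begin{cases}u_P&\text{if }2B_i\cap P\ne\emptyset,\\ u_{B_i}&\text{otherwise.}\end{cases}
\]
Clearly $v=u_P$ on $P$. Let $y\notin2P$. If $\tau_i>1/2$, then $2B_i\subset2P$. So $\varphi_i(y)\ne0$ forces $\tau_i=1/2$ and $B_i=2B_i=\{y\}$. Therefore $v(y)=u(y)$.

It remains to estimate the edges $\{y,y'\}$ with $y\in2P$. Choose $i$ with $y\in B_i$. Since $\sum_j\chi_j=1$ and $\sum_j\varphi_j\ge1$,
\begin{align*}
|v(y)-v(y')|&=\Big|\sum_{j\sim i}(a_j-a_i)(\chi_j(y)-\chi_j(y'))\Big|\\
&\le C\max_{j\sim i}|a_j-a_i|\sum_{l\sim i}|\varphi_l(y)-\varphi_l(y')|.
\end{align*}
By (Cap), the total energy of these edges is at most
\[
C\sum_{i:\,B_i\cap2P\ne\emptyset}\frac{\nu(B_i)}{\Psi(\tau_i)}\max_{j\sim i}|a_j-a_i|^p.
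\]

Suppose that no $j\sim i$ has $2B_j\cap P\ne\emptyset$. Then \eqref{avg} on $B_i^*$ bounds the $i$-th term by $CD\,\E(u;AB_i^*)$. By bounded overlap, these terms sum to at most $CD\,\E(u;6AP)$.

For the other $i$, some $j\sim i$ has $\tau_j\ge r/(\Lambda+2)$, so $\tau_i\asymp r$. There are boundedly many such $i$. For each of them, \eqref{avg} on $6P$ bounds the $i$-th term by $CD\,\E(u;6AP)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{PF1}

\begin{proof}[Proof that {\rm (PI)} implies {\rm (R)}]
Let $u=1$ on $P$ and $u=0$ on $P'$. Let $r\ge1$ be the radius of $P$, and let $J$ be the largest integer with $2^Jr\le R$. Applying \eqref{avg} along $P,2P,\dots,2^JP,2B$, we get
\begin{equation}\label{chain}
|1-u_{2B}|\le C\sum_{j=0}^J\Big(\frac{D\,\Psi(2^jr)}{\nu(2^jP)}\Big)^{1/p}\E(u;2AB)^{1/p}.
\end{equation}
By (G4) and \eqref{vd},
\[
\frac{\Psi(2^jr)}{\nu(2^jP)}\le C\,2^{-(J-j)\theta-j\gamma'}\frac{\Psi(R)}{\nu(P)}\le C\,2^{-J\min\{\theta,\gamma'\}}\frac{\Psi(R)}{\nu(P)}.
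\]
The same argument for $P'$ bounds $|u_{2B}|$. Since $(J+1)^p2^{-J\min\{\theta,\gamma'\}}\to0$ as $J\to\infty$, we obtain (R) with $A_0=2A$.
\end{proof}

\begin{proof}[Proof that {\rm (R)} implies {\rm (PI)}]
Put $A=\max\{A_0,2C_0+1\}$. Constants $c,C,C_1,C_2$ depend only on the structural constants and $A$. We choose $\e$, $\eta$, $\delta$, $R_1$ and $D$ in this order, and we prove the inequality by induction on $\lceil\log_2R\rceil$.

For any $R_1$, conditions (G1)--(G3) give ${\rm PI}(A,D,R_1)$ for some $D$. Indeed, two points of a ball $B$ of radius at most $R_1$ are joined in $AB$ by a path of bounded length, along which $\nu$ is comparable. Radii above $2\diam V$ are handled by (G4) at the end. So let $B$ have radius $R\in(R_1,2\diam V]$, and assume ${\rm PI}(A,D,R/2)$.

\smallskip\noindent{\bf Step 1: a covering by balls of equal measure.}
For $x\in B$, let $r(x)$ be the least of the numbers $1,2,4,\dots$ with $\nu(B(x,r(x)))\ge\delta\nu(B)$. Given $\eta$, use \eqref{vd} to take $\delta$ small and then $R_1$ large, so that
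\[
C_0\le r(x)\le\eta R,\qquad\delta\nu(B)\le\nu(B(x,r(x)))\le C_0\delta\nu(B).
\]
Suppose that $B(x,\lambda r(x))$ meets $B(y,\lambda r(y))$ and that $r(y)\le r(x)$. Then
\[
\nu(B(y,r(x)))\le C_\lambda\,\nu(B(x,r(x)))\le C_\lambda C_0\,\nu(B(y,r(y))).
\]
By \eqref{vd}, $r(x)/r(y)$ is bounded in terms of $\lambda$ and the structural constants.

Choose balls $P_i=B(x_i,r_i)$, $r_i=r(x_i)$, successively. Each $x_i$ maximises $r(\cdot)$ among the points of $B$ not yet covered. The balls $P_i$ cover $B$ and the balls $\frac12P_i$ are disjoint. By the previous paragraph, there is a structural $C_1\ge6$ such that $P_j\subset C_1P_i$ whenever $3P_i\cap3P_j\ne\emptyset$. For the same reason, the balls $C_1AP_i$ have overlap at most $C$.

Given $\e$, let $\eta$ be as in (R). Decrease it so that $C_1\eta\le1/2$ and $\Psi(r)\le\e\Psi(R)$ for $1\le r\le\eta R$. Then $C_1AP_i\subset AB$. For a function $u$, put $a_i=u_{P_i}$ and $e_i=\E(u;C_1AP_i)$. We have
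\begin{equation}\label{sums}
\sum_ie_i\le C\,\E(u;AB),\qquad\sum_i\nu(P_i)\le C\nu(B).
\end{equation}
The induction hypothesis gives
\begin{equation}\label{small}
\sum_{x\in P_i}|u(x)-a_i|^p\nu(x)\le\e D\,\Psi(R)\,e_i.
\end{equation}

\smallskip\noindent{\bf Step 2: comparison of two averages.}
We claim that, for all $i$ and $j$,
\begin{equation}\label{pair}
|a_i-a_j|^p\le\frac{C\e\,\Psi(R)}{\delta\,\nu(B)}\Big(\E(u;AB)+D(e_i+e_j)\Big).
\end{equation}
If $3P_i$ meets $3P_j$, this follows from \eqref{avg} on $C_1P_i$.

Otherwise, let $v_i$ and $v_j$ be given by Lemma~\ref{pin} for $P_i$ and $P_j$. Let $\tilde u$ equal $v_i$ on $2P_i$, $v_j$ on $2P_j$, and $u$ elsewhere. An edge that meets $2P_i$ lies in $3P_i$, where $\tilde u=v_i$. Hence
\[
\E(\tilde u;AB)\le\E(u;AB)+CD(e_i+e_j).
\]
Since $\tilde u=a_i$ on $P_i$ and $\tilde u=a_j$ on $P_j$, we have $|a_i-a_j|^p\le\R(P_i,P_j;A_0B)\,\E(\tilde u;AB)$. Now \eqref{R} gives \eqref{pair}.

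\smallskip\noindent{\bf Step 3: absorption.}
By Jensen's inequality and \eqref{sums},
\begin{align*}
\sum_{x\in B}|u(x)-u_B|^p\nu(x)&\le\frac1{\nu(B)}\sum_{i,j}\sum_{x\in P_i}\sum_{y\in P_j}|u(x)-u(y)|^p\nu(x)\nu(y)\\
&\le C\sum_i\sum_{x\in P_i}|u(x)-a_i|^p\nu(x)\\
&\qquad+\frac C{\nu(B)}\sum_{i,j}\nu(P_i)\nu(P_j)|a_i-a_j|^p.
\end{align*}
Insert \eqref{small} and \eqref{pair}. In the terms containing $De_i$, the factor $1/\delta$ cancels against $\nu(P_i)\le C_0\delta\nu(B)$, and similarly for $De_j$. Using \eqref{sums} again, we obtain
\[
\sum_{x\in B}|u(x)-u_B|^p\nu(x)\le C_2\Big(\e D+\frac\e\delta\Big)\Psi(R)\,\E(u;AB).
\]
Here $C_2$ does not depend on $\e,\eta,\delta,R_1$ or $D$. Take $\e=1/(2C_2)$, and then $\eta$, $\delta$ and $R_1$ as above. Finally, take $D\ge\max\{1,1/\delta\}$ large enough for the radii up to $R_1$. The last constant is then at most $D$, and the induction is complete.

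In both directions, the constants obtained depend only on the structural constants and on those in the hypothesis. This proves the statement about families.
\end{proof}

\section{Proofs of Theorems~\ref{trans} and \ref{CH}}\label{PF2}

\begin{proof}[Proof of Theorem~\ref{trans}]
Assume ${\rm HK}(\beta)$. Then (Cap) and (PI) hold. The lower bound in \eqref{two} follows from (Cap), because $B(y,r)$ is disjoint from $B(x,2r)$. The upper bound follows from \eqref{chain} with $B=B(x,2d(x,y))$, because the terms $(2^jr)^{(\beta-\alpha)/2}$ decrease geometrically.

Conversely, assume \eqref{two}. Let $P,P'$ be as in (R), and let $s$ be the smaller of their radii. Shrinking both balls to radius $s$ gives
\[
\R(P,P';(2A+1)B)\le Cs^{\beta-\alpha}=C(s/R)^\beta R^\beta s^{-\alpha}.
\]
This proves (R).

For (Cap) on $B(x,r)$, the indicator function suffices if $r<4$. Otherwise put $s=r/4$ and let $x'\in B(x,r)$. Cover the sphere of radius $\lceil3s\rceil$ about $x'$ by boundedly many balls $B(y,s)$ centred on it. For each $y$, the lower bound in \eqref{two} gives a $[0,1]$-valued function equal to $1$ on $B(x',s)$ and $0$ on $B(y,s)$. Its energy on the closed ball bounded by the sphere is at most $Cs^{\alpha-\beta}$.

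Take the minimum of these functions and extend it by $0$ outside the sphere. Then take the maximum over boundedly many $x'$ such that the balls $B(x',s)$ cover $B(x,r)$. The result is the function required in (Cap). Theorem~\ref{HKR} completes the proof.
\end{proof}

In the rest of this section we work under Assumption~\ref{part}. Put $|\nabla u|(a)=\max|u(a)-u(b)|$, where $b$ runs over the neighbours of $a$. The degrees are bounded, so $\||\nabla u|\|_p^p$ is comparable to the energy of $u$. The oscillation of $u$ on a connected set $\Gamma$ is at most $|\nabla u|(\Gamma)$.

We also use the standard fact that the conductance between two sets is comparable to the infimum of $\|\rho\|_p^p$ over the weights with $\rho(\gamma)\ge1$ for every path $\gamma$ joining them. One takes $\rho=|\nabla u|$ in one direction, and a truncated $\rho$-distance in the other.

The next lemma is known from \cite{Ki}. We include the proof because we use it again in Section~\ref{PF3}.

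\begin{Lem}\label{Em}
We have $\E_0\asymp1$, $\E_{m+1}\asymp\E_m$, $\E_k\le CL^{(\alpha-p)k}$ and $\E_{k+m}\le C\E_k\E_m$.
\end{Lem}

\begin{proof}
The first claim follows from the bound on degrees. For the second, compose a function with the parent map, or evaluate it at a chosen child and use (P2). For the third, use an $L^{|w|}$-Lipschitz cutoff function of the points $x_a$.

For the last claim we may assume that $k$ is large. Let $w\in T_n$. Let $f$ on $T_{n+k}$ be the optimal function for $w$. For $\zeta\in T_{n+k}$, let $\varphi_\zeta$ on $T_{n+k+m}$ be the optimal function for $\zeta$. Put
\begin{equation}\label{prod}
\rho=\sum_\zeta|\nabla f|(\zeta)\,|\nabla\varphi_\zeta|.
\end{equation}
By bounded overlap, $\|\rho\|_p^p\le C\E_k\E_m$.

Let $\gamma$ be a path from $S^{k+m}(w)$ to $S^{k+m}(T_n\setminus\Gamma_M(w))$. The ancestors $\zeta\in T_{n+k}$ of its vertices satisfy $\sum_\zeta|\nabla f|(\zeta)\ge1$. Since $k$ is large, $\gamma$ leaves $S^m(\Gamma_M(\zeta))$ for each such $\zeta$, so $|\nabla\varphi_\zeta|(\gamma)\ge1$. Thus $\rho(\gamma)\ge1$.
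\end{proof}

\begin{Lem}\label{tel}
The networks $H_{U,m}$ satisfy Assumption~\ref{ass} uniformly. There are $A,C$ such that, if $D\ge1$ and $\E_i\sigma_i\le D$ for all $i\le j$, then they all satisfy ${\rm PI}(A,CD,L^j)$.
\end{Lem}

\begin{proof}
As before, an $i$-block is a set $S^i(\zeta)$. By (P1), we have (G1) and $\nu(B(a,r))\asymp\min\{r,L^m\}^\alpha$ for $r\ge1$. This gives (G2). By (P2), any two $i$-blocks meeting a ball of radius comparable to $L^i$ are joined by a chain of boundedly many $i$-blocks of the network, with consecutive labels admissible. This gives (G3). Lemma~\ref{Em} gives (G4) with $\theta=p$.

For (Cap), the cases of bounded $r$ and of $r>\diam H_{U,m}$ are trivial. Otherwise, take $L^i$ comparable to $r$ but sufficiently smaller. The maximum of the optimal functions of the $i$-blocks meeting the ball has energy at most $C\E_i\asymp r^\alpha/\Psi(r)$.

For the last claim, consider an $i$-block with $i\le j$. Let $u_l$ be obtained from $u$ by averaging over each of its $l$-blocks. By (P2), the children of a vertex are connected through admissible pairs. So, with norms and energies taken on the $i$-block,
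\[
\|u_{l+1}-u_l\|_p^p\le CL^{\alpha l}\sigma_l\,\E(u)\le CD\,\Psi(L^l)\,\E(u).
\]
Summing the $p$-th roots over $l<i$ and using (G4), we get $\|u-u_i\|_p^p\le CD\Psi(L^i)\E(u)$.

A ball of radius $r\le L^j$ is covered by boundedly many $i$-blocks, where $i\le\min\{j,m\}$ and $L^i\asymp\min\{r,L^m\}$. We compare their averages along the chains above, using $\sigma_i\le D/\E_i$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CH}]
By Lemma~\ref{tel}, (1) implies (2). Applying \eqref{avg} to a ball that contains all of $H_{U,m}$ gives $\sigma_m\le C\Psi(L^m)L^{-\alpha m}\le C/\E_m$. So (2) implies (1). Finally, (2) and (3) are equivalent by Theorem~\ref{main}.
\end{proof}

\section{Proofs of Theorems~\ref{KM} and \ref{narrow}}\label{PF3}

In this section $K$ is as in Definition~\ref{alc}. Constants $c,C$ do not depend on $k$ or $m$. We begin with an upper bound for $\W_m$.

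\begin{Lem}\label{super}
We have $\W_m\E_k\le C\E_{k+m}$. Consequently, $\W_m\le C\kappa^m\le C'\E_m$.
\end{Lem}

\begin{proof}
By the minimax theorem, there is a random spanning set $\Gamma\subset T_m$ such that $\mathbb E\rho(\Gamma)\le\W_m^{-1/p}\|\rho\|_p$ for every $\rho\ge0$. Choose a vertex $a_\Gamma$ in each $\Gamma$. For a function $f$ on $T_{n+k+m}$ and $\zeta\in T_{n+k}$, put $\bar f(\zeta)=\mathbb Ef(\zeta a_\Gamma)$.

If $\zeta$ and $\zeta'$ are adjacent, then $\{\zeta,\zeta'\}\Gamma$ is connected by Lemma~\ref{geo}(1). Hence
\[
|\bar f(\zeta)-\bar f(\zeta')|^p\le C\W_m^{-1}\sum_{a\in S^m(\{\zeta,\zeta'\})}|\nabla f|(a)^p.
\]
Applying this to the optimal function for $w\in T_n$ proves the first claim. Iteration gives $\E_{lm}\ge(\W_m/C)^l\E_0$ for all $l$, so $\W_m\le C\kappa^m$. The last inequality follows from the submultiplicativity in Lemma~\ref{Em}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{KM}]
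The final assertion follows from (c) and Lemma~\ref{super}.

\smallskip\noindent{\bf (a) implies (b).} Join $w$ to $v$ by a path in $T_k$ and compare averages along it. This gives $\E_{p,m}(w,v)\ge c(k)/\sigma_m$.

\smallskip\noindent{\bf (b) implies (c).} The set $K$ meets every facet of $Q$. So its projection to each factor is non-constant, and the same holds for every cell. Fix $x\in K$. For each factor, the points of $K$ with the same projection as $x$ form a closed nowhere dense subset of $K$. Hence there are $k$ and $w,v\in T_k$ whose projections to every factor are disjoint.

By Lemma~\ref{geo}(2), a path from $S^m(w)$ to $S^m(v)$ crosses facets of $m$-blocks of every type. So its image under $\psi_m$ is spanning. If $\rho$ competes for $\W_m$, then $\rho\circ\psi_m$ gives weight at least $1$ to each such path. Therefore $c(k)\E_m\le CN_*^k\W_m$.

\smallskip\noindent{\bf (c) implies (a).} Let $D_m$ be the maximum of $1$ and the numbers $\E_i\sigma_i$, $i\le m$. It is finite. We show that, for all large $k$ and all $m$ large in terms of $k$,
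\begin{equation}\label{rec}
(\E_m\sigma_m)^{1/p}\le CN_*^k+CL^{-k}D_{m-1}^{1/p}.
\end{equation}
Once $k$ is fixed with $CL^{-k}\le1/2$, this proves that $D_m$ is bounded.

Put $j=m-k$ and $D=D_{m-1}$. Let $U=\{w,v\}$ be an adjacent pair, and let $u$ be a function on $H_{U,m}$ with energy $e$. Put
\[
Z=S^k(U),\qquad X=(e/\E_m)^{1/p}.
\]
For $\zeta\in Z$, let $u_\zeta$ be the average of $u$ on the $j$-block $S^j(\zeta)$. Let $e_\zeta$ be the energy of $u$ in a ball of radius $CL^j$ centred in this block, with $C$ large. Then $\sum_\zeta e_\zeta\le Ce$. For large $k$, Lemma~\ref{tel} gives the Poincar\'e inequality with constant $CD$ at all the radii used below.

\smallskip\noindent{\bf Step 1: long sets detect averages.}
Call a connected subset of $T_j$ \emph{long} if its diameter in the network metric is at least $c_1L^j$. The small constant $c_1$ is fixed in Step 2. Cover $S^j(\zeta)$ by boundedly many balls $P$ of radius $c_1L^j/10$, and let $v_P$ be given by Lemma~\ref{pin}. Define a weight on $T_j$ by
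\[
\rho_\zeta(a)=|\nabla u|(\zeta a)+\sum_P|\nabla v_P|(\zeta a).
\]
Then $\|\rho_\zeta\|_p^p\le CDe_\zeta$.

Let $\Gamma'$ be long and $a\in\Gamma'$. Choose $P$ containing $\zeta a$, and $b\in\Gamma'$ with $\zeta b\notin2P$. Then $v_P(\zeta a)=u_P$ and $v_P(\zeta b)=u(\zeta b)$. Hence $|u(\zeta a)-u_P|\le\rho_\zeta(\Gamma')$. Estimating $|u_P-u_\zeta|$ by \eqref{avg}, we obtain
\begin{equation}\label{long}
|u(\zeta a)-u_\zeta|\le\rho_\zeta(\Gamma')+C(De_\zeta/\E_j)^{1/p}.
\end{equation}

\smallskip\noindent{\bf Step 2: choice of a spanning set.}
Define weights on $T_j$ by
\[
h=N_*^{-k}\sum_{\zeta\in Z}\rho_\zeta,\qquad g=N_*^{-k}\sum_{\zeta\in Z}|\nabla u|(\zeta\,\cdot).
\]
By Jensen's inequality, the weight $(D^{-1/p}h+g)\circ\psi_j$ on $T_m$ has $\ell^p$-norm at most $Ce^{1/p}$. So (c) provides a spanning set $\Gamma\subset T_m$ with
\[
(h\circ\psi_j)(\Gamma)\le CD^{1/p}X,\qquad(g\circ\psi_j)(\Gamma)\le CX.
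\]

The set $\psi_j\Gamma$ is spanning. Otherwise, by Lemma~\ref{geo}(2), the projection of $\Gamma$ to some factor $Q^l$ has Euclidean diameter at most $2L^{-k}\diam Q$. For large $k$, such a set cannot meet all the facets of $Q^l$.

The facets of $Q$ have no common point, so $\Gamma$ has diameter at least $cL^m$. It therefore contains at least $cL^k$ disjoint paths, each so long that the $j$-blocks it visits have no common point as alcoves. One of these paths, $\gamma$, satisfies
\[
h(\psi_j\gamma)\le CL^{-k}D^{1/p}X.
\]

The set $\psi_j\gamma$ is long, provided that $c_1$ is small and $j$ is large. Otherwise the facets of $Q$ that it touches have a common point $y$. The path $\gamma$ passes between blocks only through facets of those types, and the reflections in them fix the image of $y$. So all its blocks share a point, a contradiction.

\smallskip\noindent{\bf Step 3: conclusion.}
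By Lemma~\ref{geo}(1), the set $Z(\psi_j\Gamma)$ is connected. So the oscillation of $u$ on it is at most $N_*^kg(\psi_j\Gamma)\le CN_*^kX$. Fix $a\in\psi_j\gamma$. By \eqref{long} and Jensen's inequality,
\begin{align*}
|u_{S^m(w)}-u_{S^m(v)}|&\le CN_*^kX+N_*^{-k}\sum_{\zeta\in Z}|u(\zeta a)-u_\zeta|\\
&\le CN_*^kX+h(\psi_j\gamma)+C\big(DN_*^{-k}e/\E_j\big)^{1/p}.
\end{align*}
Lemma~\ref{Em} gives $\E_m\le CN_*^kL^{-kp}\E_j$. So each of the last two terms is at most $CL^{-k}D^{1/p}X$. This proves \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{narrow}]
Put $\E_k'=\max_i\E_k^{(i)}$. We claim that, for large $k$ and all $m$,
\begin{equation}\label{split}
\E_{k+m}\le CN_*^k\W_m+C\E_k'\E_m.
\end{equation}
Let $w\in T_n$. Consider a path from $S^{k+m}(w)$, stopped when it first enters $S^{k+m}(T_n\setminus\Gamma_M(w))$.

If it crosses facets of $m$-blocks of every type, then its image under $\psi_m$ is spanning. Let $\rho$ be optimal for $\W_m$. The restriction of $\rho\circ\psi_m$ to $S^{k+m}(\Gamma_{M+1}(w))$ gives weight at least $1$ to the path, and the $p$-th power of its norm is at most $CN_*^k\W_m$.

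If the path avoids type $i$, use the weight \eqref{prod}, with $f$ and $|\nabla f|$ taken in the graph that defines $\E_k^{(i)}$. As in Lemma~\ref{Em}, it gives weight at least $1$ to the path, and the $p$-th power of its norm is at most $C\E_k^{(i)}\E_m$. Adding all these weights proves \eqref{split}.

Let $b_m=\kappa^{-m}\E_m$, so that $\inf b_m>0$. Choose a large $k$ with $C\kappa^{-k}\E_k'\le1/2$. By \eqref{split} and Lemma~\ref{super}, we have $b_{k+m}\le C_k+b_m/2$. Hence $\sup b_m<\infty$.

Now choose another large $k$ with $C\kappa^{-k}\E_k'\sup b_m\le\frac12\inf b_m$. Then \eqref{split} shows that $\kappa^{-m}\W_m$ is bounded below. So condition (c) of Theorem~\ref{KM} holds.

Finally, let $Q$ be a simplex. By Lemma~\ref{geo}(2), all the alcoves of a path that avoids one type have a common point. Such a path cannot join $S^k(w)$ to $S^k(T_{|w|}\setminus\Gamma_M(w))$. So $\E_k'=0$ for every $k$ and every $p$.
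\end{proof}

\section{List of definitions and notations}

\noindent{\bf Definitions}\\
adjacent, alcove, block, folding, spanning, type --- Section~\ref{ALC}\\
admissible pair --- Section~\ref{HOM}\\
conductively homogeneous --- Definition~\ref{defCH}\\
knight move --- Theorem~\ref{KM}\\
network, structural constant --- Section~\ref{NET}\\

\noindent{\bf Notations}\\
(Cap), (G1)--(G4), $\Psi$ --- Assumption~\ref{ass}\\
(PI), ${\rm PI}(A,D,\varrho)$, (R) --- Definition~\ref{PIR}\\
$\E(u;U)$, $\R(P,P';U)$ --- Section~\ref{NET}\\
$\E_m$, $\E_{p,m}$, $\sigma_m$ --- Definition~\ref{defCH}\\
$\E_m^{(i)}$, $\W_m$, $\kappa$ --- Definition~\ref{defW}\\
$H_{U,m}$, $S^m(U)$, $\Gamma_M(w)$ --- Section~\ref{HOM}\\
${\rm HK}(\beta)$ --- Section~\ref{HEAT}

\begin{thebibliography}{99}
\bibitem{AE} R.~Anttila and S.~Eriksson-Bique, \emph{The combinatorial Loewner property and super-multiplicativity inequalities for symmetric self-similar metric spaces}, arXiv:2408.15692.
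\bibitem{BB1} M.~T. Barlow and R.~F. Bass, \emph{The construction of Brownian motion on the Sierpinski carpet}, Ann. Inst. Henri Poincar\'e \textbf{25} (1989), 225--257.
\bibitem{BB2} M.~T. Barlow and R.~F. Bass, \emph{Brownian motion and harmonic analysis on Sierpinski carpets}, Canad. J. Math. \textbf{51} (1999), 673--744.
\bibitem{BB3} M.~T. Barlow and R.~F. Bass, \emph{Stability of parabolic Harnack inequalities}, Trans. Amer. Math. Soc. \textbf{356} (2004), 1501--1533.
\bibitem{BCK} M.~T. Barlow, T.~Coulhon and T.~Kumagai, \emph{Characterization of sub-Gaussian heat kernel estimates on strongly recurrent graphs}, Comm. Pure Appl. Math. \textbf{58} (2005), 1642--1677.
\bibitem{BoK} M.~Bonk and B.~Kleiner, \emph{Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary}, Geom. Topol. \textbf{9} (2005), 219--246.
\bibitem{Bou} N.~Bourbaki, \emph{Lie Groups and Lie Algebras, Chapters 4--6}, Springer, 2002.
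\bibitem{BK} M.~Bourdon and B.~Kleiner, \emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn. \textbf{7} (2013), 39--107.
\bibitem{EB} S.~Eriksson-Bique, \emph{On the resistance conjecture}, preprint, 2026.
\bibitem{GT} A.~Grigor'yan and A.~Telcs, \emph{Harnack inequalities and sub-Gaussian estimates for random walks}, Math. Ann. \textbf{324} (2002), 521--556.
\bibitem{HK} J.~Heinonen and P.~Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. \textbf{181} (1998), 1--61.
\bibitem{HKST} J.~Heinonen, P.~Koskela, N.~Shanmugalingam and J.~Tyson, \emph{Sobolev Spaces on Metric Measure Spaces}, Cambridge University Press, 2015.
\bibitem{Jo} P.~W. Jones, \emph{Quasiconformal mappings and extendability of functions in Sobolev spaces}, Acta Math. \textbf{147} (1981), 71--88.
\bibitem{Ki} J.~Kigami, \emph{Conductive homogeneity of compact metric spaces and construction of $p$-energy}, Mem. Eur. Math. Soc. \textbf{5} (2023).
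\bibitem{KO} J.~Kigami and Y.~Ota, \emph{Conductive homogeneity of locally symmetric polygon-based self-similar sets}, arXiv:2505.23057.
\bibitem{KZ} S.~Kusuoka and X.~Y. Zhou, \emph{Dirichlet forms on fractals: Poincar\'e constant and resistance}, Probab. Theory Related Fields \textbf{93} (1992), 169--196.
\bibitem{MS} M.~Murugan and R.~Shimizu, \emph{First-order Sobolev spaces, self-similar energies and energy measures on the Sierpi\'nski carpet}, Comm. Pure Appl. Math. \textbf{78} (2025); arXiv:2308.06232.
\bibitem{GSC} \emph{Poincar\'e inequalities on generalized Sierpi\'nski carpets}, preprint, arXiv:2612.16067.
\end{thebibliography}

\end{document}
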